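\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\dist}{{\rm dist}}

\title[Entropy of very general Cremona transformations]{Topological entropy of very general Cremona transformations of projective three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a very general birational self map $F$ of $\PP^3$, in any irreducible component of the space of such maps, has topological entropy $\log \max(\deg F, \deg F^{-1})$. Thus Friedland's entropy conjecture, which is false for arbitrary rational maps, is generically true for Cremona transformations of $\PP^3$. The main new case is $\deg F = \deg F^{-1}$, where $F$ is not cohomologically hyperbolic. It includes the classical quadro-quadric and cubo-cubic transformations.
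\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are complex. Our subject is the following question.

\begin{question}\label{question}
Let $F$ be a very general birational self map of $\PP^3$. Is the topological entropy of $F$ determined by its degrees?
\end{question}

We write $\deg F$ for the degree of coprime forms defining $F$, $I(F)$ for the indeterminacy locus, and $\htop(F)$ for the topological entropy. The dynamical degrees of $F$ are $\lambda_0 = \lambda_3 = 1$, $\lambda_1(F) = \lim (\deg F^n)^{1/n}$ and $\lambda_2(F) = \lambda_1(F^{-1})$. For holomorphic self maps of projective manifolds, Gromov and Yomdin (\cite{Gr03}, \cite{Yo87}) proved that
\begin{equation}\label{formula}
\htop(F) = \log \max_i \lambda_i(F)\,\, .
\end{equation}
Friedland (\cite{Fr91}) conjectured the same for rational maps. Dinh and Sibony (\cite{DS05}) proved the inequality $\le$, and Guedj (\cite{Gu05a}) showed that equality can fail. Given a countable field $k \subset \CC$, we call a complex point of an irreducible $k$-variety {\it generic over $k$} if it lies on no proper $k$-subvariety. Further notation is collected in Section 2.

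Our main result answers Question (\ref{question}).

\begin{theorem}\label{main}
Let $f$ be any birational self map of $\PP^3$, defined over a countable algebraically closed field $k \subset \CC$. Let $A \in {\rm PGL}_4(\CC)$ be generic over $k$ and put $F = A \circ f$. Then:
\begin{enumerate}
\item
$\lambda_1(F) = \deg f$, $\lambda_2(F) = \deg f^{-1}$ and
$$\htop(F) = \log \max (\deg f, \deg f^{-1})\,\, .$$
\item
If $\deg f \ge \deg f^{-1}$, then for each $\eta > 0$ there is a compact set $K \subset \PP^3 \setminus I(F)$ such that $F(K) \subset K$ and $\htop(F \vert K) > \log \deg f - \eta$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let ${\mathcal B}$ be an irreducible component of the variety of birational self maps of $\PP^3$ of a given degree. Then (\ref{formula}) holds for all $F \in {\mathcal B}$ outside a countable union of proper subvarieties.
\end{corollary}

Both are proved in Section 5. For instance, a very general quadro-quadric transformation has entropy $\log 2$. A very general cubo-cubic transformation has entropy $\log 3$, and so does the standard Cremona involution followed by a very general linear map.

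Earlier work on (\ref{formula}) has concentrated on {\it cohomologically hyperbolic} maps, those for which one dynamical degree exceeds all the others. Guedj (\cite{Gu05b}) treated maps of large topological degree. For birational surface maps, the formula holds under the energy condition of Bedford and Diller, by work of Dujardin (\cite{BD05}, \cite{Du06}; see also \cite{JR18}). In higher dimension, De Th\'elin and Vigny (\cite{DV10}) treated generic birational maps under a condition on the dimensions of the indeterminacy loci. The result closest to ours is due to Vigny (\cite{Vi14}). For a rational self map $f$ of a projective space with one dominant degree, and under some further hypotheses, he constructed a measure of the expected entropy for $f \circ A$ when $A$ is outside a pluripolar set.

The map $F$ in Theorem (\ref{main}) is cohomologically hyperbolic exactly when $\deg f \not= \deg f^{-1}$. In that case, the new points are that nothing is assumed about $f$ and that the exceptional set is a countable union of subvarieties. To our knowledge, the case $\deg f = \deg f^{-1}$ was open even in degree two. Note that maps with $\lambda_1 = \lambda_2$ need not preserve a fibration (\cite{BCK14}), so one cannot expect to reduce this case to lower dimension.

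Theorem (\ref{main}) is deduced from an analytic statement and an algebraic one. Let $\omega$ be the Fubini-Study form. Let $U_n$ be the Zariski open set of points $x$ such that none of $x, F(x), \dots, F^{n-1}(x)$ is in $I(F)$. Let $h_c(F)$ be the supremum of $\htop(F \vert K)$ over compact sets $K \subset \PP^3 \setminus I(F)$ with $F(K) \subset K$, the empty set having entropy $0$. The analytic statement says that a lack of entropy produces a current which shrinks in the past but grows too slowly in the future.

\begin{theorem}\label{current}
Let $F$ be a birational self map of $\PP^3$ with $\deg F^n = d^n$ for all $n \ge 1$. Assume that $h_c(F) < \log \rho < \log d$. Then there are an integer $q \ge 1$, a constant $C > 0$ and a non-zero closed positive current $S$ of bidimension $(1,1)$ on $\PP^3$ such that, for every positive multiple $n$ of $q$:
\begin{enumerate}
\item
$\int_{U_n} S \wedge (F^n)^*\omega \le \rho^n$.
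\item
$\int_{\PP^3 \setminus I(F^{-n})} S \wedge (F^{-n})^*\omega \le \rho^{-n}$.
\item
Let $x \in \PP^3 \setminus U_n$. Let $G$ be a rational map from $\PP^3$ to a projective space, given by forms of degree $M$ which include all monomials of degree $M$ in three linear forms cutting out $x$. Then
$$\int_{\PP^3 \setminus I(G \circ F^{-n})} S \wedge (G \circ F^{-n})^*\omega \le CM\rho^{-n}\,\, .$$
\end{enumerate}
\end{theorem}

Let $U(F)$ be the open set where $F$ is a local isomorphism. We call an irreducible curve $Z$ {\it expanding} if
$$\liminf_{n \to \infty}\, (\deg F)^{-n} \int_{Z \cap U_n} (F^n)^*\omega > 0\,\, .$$

\begin{proposition}\label{generic}
Let $F = A \circ f$ be as in Theorem (\ref{main}), with $d := \deg f \ge 2$. Then:
\begin{enumerate}
\item
For $z \in \PP^3(k)$, the points $F^n(A(z))$ $(n \ge 0)$ are all defined and lie in $U(F)$. Any surface in $\PP^3$ contains $F^n(A(z))$ for only finitely many $n$.
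\item
$\deg F^n = d^n$ for all $n \ge 1$.
\item
If $Z \subset \PP^3$ is an irreducible curve defined over a field of transcendence degree at most $1$ over $k$, then $A(Z)$ is expanding.
\end{enumerate}
\end{proposition}

The surface in (1) and the curve in (3) are allowed to depend on $A$. Theorem (\ref{current}) is proved in Section 3 and Proposition (\ref{generic}) in Section 4.

Several ingredients have predecessors. The current $S$ is obtained by a weighted form of the length-area argument used for Ahlfors currents (see \cite{Br99}). The use of Siu's inequality to compare three pull-backs of a polarization, as in Lemma (\ref{three}), is due to Matsuzawa and Wang (\cite{MW24}) and Xie (\cite{Xi24}). Dense orbits near a fixed point with independent multipliers appear in \cite{ABR11}. Degenerating $A$ to a linear projection in order to check a generic condition is in the spirit of \cite{DV10} and \cite{Vi14}.

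We do not construct a measure of maximal entropy, and our analysis of the current $S$ uses both invertibility and dimension three. So the following is left open.

\begin{question}\label{question2}
Let $f$ be a dominant rational self map of $\PP^N$ and let $A$ be a very general linear map.
\begin{enumerate}
\item
Does $A \circ f$ satisfy (\ref{formula})?
\item
Does $A \circ f$ have a measure of maximal entropy?
\end{enumerate}
\end{question}

\section{Preliminaries.}

Here we fix notation and prepare the tools from entropy theory, intersection theory and pluripotential theory. We normalize $dd^c$ so that $\omega = dd^c \log \Vert x \Vert$ has mass $1$ on a line.

Let $F$ be a birational self map of $\PP^3$ and let $\widehat{F} : \CC^4 \to \CC^4$ be a lift by coprime forms. Then $\dim I(F) \le 1$. There is a form $s$ with $\widehat{F^{-1}} \circ \widehat{F} = s \cdot {\rm id}$. Its zero set $J(F)$ is empty or of pure dimension $2$, and
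$$U(F) = \PP^3 \setminus J(F) = \{x \notin I(F)\, \vert\, F(x) \notin I(F^{-1})\}\,\, .$$
The map $F$ is an isomorphism from $U(F)$ onto $U(F^{-1})$. For an irreducible subvariety $Y \not\subset I(F)$, we write $F(Y)$ for the closure of $F(Y \setminus I(F))$. If $F = A \circ f$, then
$$I(F) = I(f)\, ,\,\, J(F) = J(f)\, ,\,\, I(F^{-1}) = A(I(f^{-1}))\, ,\,\, J(F^{-1}) = A(J(f^{-1}))\,\, .$$

For an irreducible curve $Z$, the number $\int_{Z \cap U_n} (F^n)^*\omega$ is zero if $Z$ misses $U_n$. Otherwise it is the degree of the pull-back of ${\mathcal O}(1)$ to the normalization of $Z$ under the morphism induced by $F^n$. Thus being expanding is an algebraic condition on the pair $(F, Z)$, preserved by field automorphisms of $\CC$. If $Z$ meets $U(F)$, then $Z$ is expanding if and only if $F(Z)$ is.

A subset of $\bigcap_m U_m$ is $(n, \epsilon)$-separated if any two of its points satisfy $\dist (F^i(x), F^i(y)) > \epsilon$ for some $0 \le i < n$. If $s(n, \epsilon)$ is the largest cardinality of such a set, then
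$$\htop(F) = \sup_{\epsilon > 0}\, \limsup_{n \to \infty} \frac{1}{n} \log s(n, \epsilon)$$
(\cite{DS05}, \cite{Gu05a}). Clearly $h_c(F) \le \htop(F)$. A separated set stays separated after a small perturbation, so one may use only points whose two-sided orbits lie in $U(F)$. Hence $\htop(F) = \htop(F^{-1})$.

We use Yomdin's theorem in its local form (\cite[Theorem 1.8]{Yo87}; see also \cite{Gr87}). For a self map $g$, put $B_n(x, \epsilon) = \{y\, \vert\, \dist (g^i(x), g^i(y)) < \epsilon \text{ for } 0 \le i \le n\}$.

\begin{theorem}\label{yomdin}
Let $g$ be a $C^{\infty}$ self map of a compact Riemannian manifold and let $\ell$ be a compact $C^{\infty}$ submanifold. For each $\eta > 0$ there are $\epsilon > 0$ and $C > 0$ such that, for all $x$ and $n$, the volume of $g^n(\ell \cap B_n(x, \epsilon))$, counted with multiplicity, is at most $Ce^{\eta n}$.
\end{theorem}

\begin{corollary}\label{area}
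Let $g$ be a rational self map of $\PP^3$, let $K \subset \PP^3 \setminus I(g)$ be compact and let $\ell$ be a line. Put $K_n = \{x\, \vert\, x, g(x), \dots, g^{n-1}(x) \in K\}$ and $K_{\infty} = \bigcap_n K_n$. Then
$$\limsup_{n \to \infty} \frac{1}{n} \log \int_{\ell \cap K_n} (g^n)^*\omega \le \htop(g \vert K_{\infty})\,\, .$$
\end{corollary}

\begin{proof}
If $K_{\infty}$ is empty, so is $K_n$ for large $n$. Otherwise put $h = \htop(g \vert K_{\infty})$. Embed $\PP^3$ smoothly in $\RR^{\nu} \subset S^{\nu}$. With a tubular retraction and a cut-off function, we obtain a $C^{\infty}$ self map of $S^{\nu}$ which agrees with $g$ near $K$ in $\PP^3$. Fix $\eta > 0$ and take $\epsilon$ from Theorem (\ref{yomdin}) for this map.

For some $m \ge 1$, the set $K_{\infty}$ is covered by at most $e^{m(h + \eta)}$ open sets $B_m(x, \epsilon/2)$. By compactness they cover $K_{n_0}$ for some $n_0$. If $x \in K_n$, then $g^{im}(x) \in K_{n_0}$ whenever $im \le n - n_0$. Record a member of the cover containing each of these points, and record the boundedly many remaining iterates in a fixed finite cover by balls of radius $\epsilon/2$. This covers $K_n$ by $O(e^{n(h + \eta)})$ sets of the form $B_n(x, \epsilon)$. So the integral is $O(e^{n(h + 2\eta)})$.
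\end{proof}

The next statement is Siu's inequality (\cite[Theorem 2.2.15]{La04}).

\begin{theorem}\label{siu}
Let $\alpha$ and $\beta$ be nef $\QQ$-divisors on a projective variety of dimension $m$. If $(\alpha^m) > m(\alpha^{m-1}.\beta)$, then $\alpha - \beta$ is big.
\end{theorem}

Let $S$ be a closed positive current of bidimension $(1,1)$ on $\PP^3$. Its mass on a set is measured by $S \wedge \omega$, and $\Vert S \Vert$ is the total mass. We use the following facts (\cite[Chapter III, \S 2]{De12}, \cite[4.1.15]{Fe69}). By the Skoda-El Mir theorem, a closed positive current of finite mass outside a subvariety extends by zero to a closed current. In particular ${\mathbf 1}_Y S$ is closed for every subvariety $Y$. By the support theorems, $S$ has no mass on points. If $S$ is carried by an irreducible curve $Y$, then it is a multiple of $[Y]$. A closed positive current carried by a submanifold is a closed positive current on that submanifold.

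\begin{proposition}\label{class}
Let $Y \subset \PP^3$ be an irreducible subvariety. Assume that $S$ is carried by $Y$ and has no mass on proper subvarieties of $Y$. Let $W \to Y$ be a projective resolution. Then there is a linear form $\sigma$ on ${\rm NS}(W)_{\RR}$, non-negative on effective divisors, such that
$$\sigma(g^*{\mathcal O}(1)) = \int_{Y^0} S \wedge g^*\omega$$
for every morphism $g$ from $W$ to a projective space. Here $Y^0$ is any dense Zariski open subset of $Y$ over which $W \to Y$ is an isomorphism.
\end{proposition}

\begin{proof}
Embed $W$ in a projective space and let $\omega_W$ be the induced K\"ahler form. After shrinking $Y^0$, the embedding is given on $Y^0$ by a tuple $P$ of forms of some degree $m$ with no common zero on $Y^0$. Put $\psi = \frac{1}{m}\log \Vert P(x) \Vert - \log \Vert x \Vert$. For each $t$,
$$\int_{Y^0 \cap \{\psi > -t\}} S \wedge \omega_W \le m \int_{\PP^3} S \wedge (\omega + dd^c \max(\psi, -t)) = m \Vert S \Vert\,\, .$$
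So $S \vert Y^0$ has finite mass on $W$. Its extension by zero $\widetilde{S}$ is closed and has no mass on proper subvarieties. Define $\sigma(D) = \int \widetilde{S} \wedge c_1(D)$. The displayed formula is then clear.

Let $D$ be the zero divisor of a section $s$. Choose a smooth metric with curvature form $\theta \ge -c\,\omega_W$, where $c > 0$. The current $\theta + dd^c \max(\log \vert s \vert, -t)$ is $\ge -c\,\omega_W$ and vanishes where $\vert s \vert > e^{-t}$. Hence
$$\sigma(D) \ge -c \int_{\{\vert s \vert \le e^{-t}\}} \widetilde{S} \wedge \omega_W\,\, ,$$
and the right hand side tends to $0$ as $t \to \infty$.
\end{proof}

Finally we need an inequality of Caccioppoli type. For real Lipschitz functions $w$, $u$ on $\PP^1$, put $\Vert w\, du \Vert^2 = \int w^2\, du \wedge d^cu$.

\begin{lemma}\label{energy}
Let $\theta \ge 0$ be a smooth $(1,1)$-form on $\PP^1$. Let $w$ and $u$ be Lipschitz functions with $0 \le u \le 1$ and $\theta + dd^cu \ge 0$. Put $b = \int w^2 \theta$. Then
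$$\Vert w\, du \Vert \le 2 \Vert dw \Vert + \sqrt{b}\,\, ,\qquad \int w^2(\theta + dd^cu) \le 2b + 5 \Vert dw \Vert^2\,\, .$$
\end{lemma}

\begin{proof}
Integration by parts and the Cauchy-Schwarz inequality give
$$\Vert w\, du \Vert^2 = -\int w^2u\, dd^cu - 2\int wu\, dw \wedge d^cu \le b + 2\Vert dw \Vert\, \Vert w\, du \Vert\,\, ,$$
which implies the first inequality. In the same way,
$$\int w^2(\theta + dd^cu) \le b + 2\Vert dw \Vert\, \Vert w\, du \Vert \le b + 4\Vert dw \Vert^2 + 2\sqrt{b}\, \Vert dw \Vert\,\, ,$$
which implies the second.
\end{proof}

\section{Proof of Theorem (\ref{current}).}

We shall iterate a line while discarding the parts which come very close to $I(F)$. By Corollary (\ref{area}), the growth of the remaining area must eventually slow down. The current $S$ is a limit of the weighted curves seen at the moment when this happens.

Note that $\rho > 1$. Fix $q$ with $R := \rho^q \ge 16$. Choose a point whose forward orbit lies in $U(F)$, and a line $\ell$ through it which misses $I(F^n)$ for all $n \ge 1$. Very general choices will do. Then
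$$\gamma_j := F^{qj} \vert \ell : \ell \to \PP^3$$
is a morphism with $\int \gamma_j^*\omega = d^{qj}$.

Let $P$ be a tuple of forms of some degree $m$ whose common zero set is $\PP^3 \setminus U_q$. Scale $P$ so that
$$\psi := \frac{1}{m} \log \Vert P(x) \Vert - \log \Vert x \Vert \le 0\,\, .$$
For a real parameter $L \ge 1$, put
$$\chi = \max \Big(0, 1 + \frac{\psi}{L}\Big)\,\, ,\qquad w_j = \prod_{i=0}^{j-1} \chi \circ \gamma_i\,\, ,\qquad a_j = \int_{\ell} w_j^2\, \gamma_j^*\omega\,\, ,$$
with $w_0 = 1$. The function $\chi$ is Lipschitz, $0 \le \chi \le 1$ and $dd^c\chi \ge -\omega/L$. As $L \to \infty$, it tends to $1$ uniformly on compact subsets of $U_q$.

\begin{lemma}\label{peak}
For each $L$ there is an integer $N = N(L) \ge 0$ such that $a_N > 0$ and
\begin{equation}\label{bounds}
a_j \le R^{j-N}a_N\,\, ,\qquad \Vert dw_j \Vert^2 \le \frac{R^{j-N}a_N}{L}
\end{equation}
for all $j \ge 0$. Moreover, $N(L) \to \infty$ as $L \to \infty$.
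\end{lemma}

\begin{proof}
Apply Corollary (\ref{area}) to $g = F^q$ and $K = \{\psi \ge -L\} \subset U_q$. The function $w_j$ vanishes outside $K_j$. The compact set $\bigcup_{0 \le i < q} F^i(K_{\infty})$ misses $I(F)$ and is mapped into itself by $F$. So
$$\htop(g \vert K_{\infty}) \le q\, h_c(F) < \log R\,\, ,$$
and $a_j/R^j \to 0$ as $j \to \infty$. Let $N$ be an index at which $a_j/R^j$ is largest. This gives the first inequality, and $a_N > 0$ because $a_0 = 1$.

For fixed $j$ we have $a_j \le d^{qj}$, and $a_j \to d^{qj}$ as $L \to \infty$ because $\ell \setminus U_{qj}$ is finite. Since $d^q > R$, the maximum $a_N/R^N$ tends to infinity with $L$. It is at most $(d^q/R)^N$, so $N \to \infty$.

Lemma (\ref{energy}), applied to $w_j$, $u = \chi \circ \gamma_j$ and $\theta = \gamma_j^*\omega/L$, gives
$$\Vert dw_{j+1} \Vert \le \Vert dw_j \Vert + \Vert w_j\, du \Vert \le 3 \Vert dw_j \Vert + \sqrt{a_j/L}\,\, .$$
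As $dw_0 = 0$ and $\sqrt{R} \ge 4$, the second inequality follows by induction on $j$.
\end{proof}

Define a positive current $S_L$ of bidimension $(1,1)$ and of mass $1$ by
$$\langle S_L, \beta \rangle = \frac{1}{a_N} \int_{\ell} w_N^2\, \gamma_N^*\beta\,\, .$$
For a smooth $1$-form $\alpha$, the Cauchy-Schwarz inequality and (\ref{bounds}) give
$$\vert \langle S_L, d\alpha \rangle \vert = \frac{2}{a_N} \Big\vert \int_{\ell} w_N\, dw_N \wedge \gamma_N^*\alpha \Big\vert \le \frac{C_{\alpha}}{a_N} \Vert dw_N \Vert \sqrt{a_N} \le \frac{C_{\alpha}}{\sqrt{L}}\,\, ,$$
where $C_{\alpha}$ depends only on $\alpha$. Let $S$ be a weak limit of $S_L$ along a sequence $L \to \infty$. Then $S$ is closed, positive and of mass $1$.

Fix $n = qj$, and take $L$ so large that $N \ge j$. It is enough to prove (1), (2), (3) after inserting in the integral a smooth function $0 \le \tau \le 1$ with compact support in the domain of integration.

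We first prove (1). On the support of $\tau$, the product $\prod_{0 \le i < j} \chi \circ F^{qi}$ tends uniformly to $1$. Hence
$$\langle S_L, \tau\, (F^n)^*\omega \rangle \le (1 + o(1)) \frac{a_{N+j}}{a_N} \le (1 + o(1)) R^j\,\, ,$$
and (1) follows.

Next, $F^{-n} \circ \gamma_N = \gamma_{N-j}$ and $w_N \le w_{N-j}$. Therefore
$$\langle S_L, \tau\, (F^{-n})^*\omega \rangle \le \frac{a_{N-j}}{a_N} \le R^{-j}\,\, ,$$
and (2) follows.

It remains to prove (3). Since $x \notin U_{qj}$, there is $0 \le i < j$ such that $x \in U_{qi}$ and $x' := F^{qi}(x) \notin U_q$. Suppose that $w_N(t) > 0$. Then $\psi(\gamma_{N-j+i}(t)) > -L$. As $P(x') = 0$, this gives
$$\dist (\gamma_{N-j+i}(t), x') \ge c_1e^{-mL}\,\, .$$
The map $F^{qi}$ is holomorphic near $x$, so
$$\dist (\gamma_{N-j}(t), x) \ge c_2e^{-mL}\,\, .$$
Here $c_1, c_2 > 0$ are independent of $L$ and $t$.

Scale the forms defining $G$ so that $\varphi(y) := \frac{1}{M} \log \Vert G(y) \Vert - \log \Vert y \Vert \le 0$. By the assumption on $G$, we have $\varphi \ge \log \dist (\cdot, x) - c_3$ for a constant $c_3$. Consequently, for large $L$, we have $\varphi \circ \gamma_{N-j} > -2mL$ wherever $w_N > 0$. Put
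$$u = \max \Big(0, 1 + \frac{\varphi \circ \gamma_{N-j}}{2mL}\Big)\,\, ,\qquad \theta = \frac{\gamma_{N-j}^*\omega}{2mL}\,\, .$$
Then $\theta + dd^cu \ge 0$ on $\ell$, and on the open set $\{w_N > 0\}$,
$$(G \circ \gamma_{N-j})^*\omega = 2mLM(\theta + dd^cu)\,\, .$$
By Lemma (\ref{energy}) and (\ref{bounds}),
$$\langle S_L, \tau\, (G \circ F^{-n})^*\omega \rangle \le \frac{2mLM}{a_N} \int_{\ell} w_{N-j}^2(\theta + dd^cu) \le (2 + 10m)MR^{-j}\,\, .$$
So (3) holds with $C = 2 + 10m$, and Theorem (\ref{current}) is proved.

\section{Proof of Proposition (\ref{generic}).}

Any two elements of ${\rm PGL}_4(\CC)$ which are generic over $k$ are conjugate under ${\rm Aut}\,(\CC/k)$, and the assertions are invariant under this group. So in each argument we are free to choose a convenient generic $A$.

We begin with (1). Fix $z$, and choose $a \in U(f)$ with $f(a) \not= z$. Take affine coordinates $y$ centered at $f(a)$ in which $z$ is a finite point with three non-zero coordinates. Then take affine coordinates $x$ centered at $a$ in which $f(x) = x + O(\vert x \vert^2)$. Let ${\mathbf B} \subset U(f)$ be a closed ball about $x = 0$ on which $\Vert df \Vert \le 4/3$.

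Put $D = {\rm diag}\,(1, 2, 3)$, and let $A_{\epsilon}$ be the projective transformation given by $x = \epsilon Dy$. For small $\epsilon > 0$, the map $F_{\epsilon} = A_{\epsilon} \circ f$ sends ${\mathbf B}$ into its interior with Lipschitz constant at most $4\epsilon$, and $A_{\epsilon}(z)$ is in the interior of ${\mathbf B}$. The difference of the maps $(\epsilon D)^{-n-1}F_{\epsilon}^{n+1}$ and $(\epsilon D)^{-n}F_{\epsilon}^n$ is $O((16\epsilon)^n \vert x \vert^2)$. So these maps converge on ${\mathbf B}$ to a map $\phi$ with
$$\phi \circ F_{\epsilon} = \epsilon D \phi\,\, ,\qquad \phi(x) = x + O(\vert x \vert^2)\,\, ,$$
uniformly in $\epsilon$. Thus $\phi(A_{\epsilon}(z)) = \epsilon Dz + O(\epsilon^2)$ has three non-zero coordinates when $\epsilon$ is small. Fix such an $\epsilon < 1/100$.

For $A$ near $A_{\epsilon}$, the map $F = A \circ f$ sends ${\mathbf B}$ into itself with Lipschitz constant at most $5\epsilon$, and $A(z) \in {\mathbf B}$. So the orbit of $A(z)$ stays in $U(F)$. Let $a_A$ be the fixed point and $L_A$ the differential there. We may assume that $\Vert L_A^{-1} \Vert \le 2/\epsilon$. Then $L_A^{-n}(F^n - a_A)$ converges uniformly in $A$ and $x$, the successive differences being $O((50\epsilon)^n)$. Diagonalizing $L_A$, we obtain a map $\phi_A$, depending continuously on $A$ and biholomorphic near $a_A$, such that
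$$\phi_A(F^n(A(z))) = (\mu_1^nu_1, \mu_2^nu_2, \mu_3^nu_3)\,\, ,\qquad u_1u_2u_3 \not= 0\,\, .$$

The eigenvalue map $A \mapsto (\mu_1, \mu_2, \mu_3)$ is a submersion near $A_{\epsilon}$, as one sees by varying $D$. Hence almost every $A$ near $A_{\epsilon}$ is generic over $k$ and has $\log \vert \mu_1 \vert$, $\log \vert \mu_2 \vert$, $\log \vert \mu_3 \vert$ linearly independent over $\QQ$. Choose such an $A$.

In the coordinates $\phi_A$, the equation of a surface is a non-zero convergent power series, with coefficients $c_{\nu}$ say. For large $n$, its value at $F^n(A(z))$ is $\sum_{\nu} c_{\nu}u^{\nu}(\mu^{\nu})^n$. The numbers $\vert \mu^{\nu} \vert$ are pairwise distinct and tend to $0$. So, among the terms with $c_{\nu} \not= 0$, the one with the largest $\vert \mu^{\nu} \vert$ dominates the sum of the others for large $n$. The value is then non-zero, and (1) is proved.

We turn to (2). If the components of $\widehat{F}^n$ had a common factor, there would be an irreducible surface disjoint from $U_n$. Follow a general point of an irreducible surface for $n$ steps. Either it stays in $U(F)$, or it first leaves $U(F)$ at a general point of a component $E$ of $J(f)$. Such a point is not in $I(F)$, and is mapped to a general point of $A(f(E))$. The variety $f(E)$ has a $k$-point. So by (1), a general point of $A(f(E))$ stays in $U(F)$ for $n$ steps. In both cases the surface meets $U_n$, and (2) is proved.

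The rest of this section is devoted to (3). Choose $B, B' \in {\rm GL}_4(\CC)$ whose $32$ entries are algebraically independent over $k$. From now on put
$$A_{\epsilon} = B \cdot {\rm diag}\,(1, 1, \epsilon, \epsilon) \cdot B'\,\, ,\qquad F_{\epsilon} = A_{\epsilon} \circ f\,\, .$$
For rational $\epsilon > 0$, the map $A_{\epsilon}$ is generic over $k$. Limits $\epsilon \to 0$ are taken along sequences of such values. The map $A_0$ is a linear projection from the line $\Lambda$ onto the line $\ell$, where
$$\Lambda = (B')^{-1}\{x_0 = x_1 = 0\}\,\, ,\qquad \ell = B\{x_2 = x_3 = 0\}\,\, .$$
Let $k'$ be the algebraic closure of $k(B')$.

If a plane $H$ is generic over $k$, then it contains the image of no component of $J(f)$. So the divisor $f^*H$ is reduced and irreducible of degree $d$. In particular, the base locus of the pencil $\{f^*H\, \vert\, H \supset \Lambda\}$ has dimension $1$. It is defined over $k'$, so $\ell$ misses it. Thus $F_0$ is holomorphic near $\ell$, and $F_0 \vert \ell$ is a self map of $\ell$ of degree $d$.

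\begin{lemma}\label{trap}
Let $Z_{\epsilon}$ be irreducible curves converging, as cycles, to $Z_0$. Assume that some component $D$ of $Z_0$ lies in no plane containing $\Lambda$. Then $A_{\epsilon}(Z_{\epsilon})$ is expanding for $F_{\epsilon}$ when $\epsilon$ is small.
\end{lemma}

\begin{proof}
Choose an open neighborhood $V$ of $\ell$ whose closure misses the base locus of the pencil. For small $\epsilon \ge 0$, the map $F_{\epsilon}$ is holomorphic near $\overline{V}$ and $F_{\epsilon}(\overline{V}) \subset V$. Put
$$v_{\epsilon} = \frac{1}{d} \log \Vert A_{\epsilon}\widehat{f}(x) \Vert - \log \Vert x \Vert\,\, ,\qquad g_{\epsilon} = \sum_{n \ge 0} d^{-n}\, v_{\epsilon} \circ F_{\epsilon}^n\,\, .$$
The series converges uniformly in $\epsilon$ and $x \in \overline{V}$. So $g_{\epsilon}$ is continuous and $g_{\epsilon} \to g_0$ uniformly. On $V$ we have
$$T_{\epsilon} := \omega + dd^cg_{\epsilon} = \lim_{n \to \infty} d^{-n}(F_{\epsilon}^n)^*\omega\,\, ,$$
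with uniform convergence of potentials.

The restriction $T_0 \vert \ell$ is a probability measure with continuous potential, so it has no atoms. The map $A_0 : D \setminus \Lambda \to \ell$ is non-constant, so its image is cofinite. Hence the positive measure $[Z_0] \wedge A_0^*T_0$ is non-zero on some open set $O \Subset \PP^3 \setminus \Lambda$.

For small $\epsilon$ we have $A_{\epsilon}(O) \subset V$. By uniform convergence of potentials, $[Z_{\epsilon}] \wedge A_{\epsilon}^*T_{\epsilon}$ converges weakly to $[Z_0] \wedge A_0^*T_0$ on $O$. Therefore $[A_{\epsilon}(Z_{\epsilon})] \wedge T_{\epsilon} \not= 0$ on $V$ for small $\epsilon$. This measure is the weak limit of $d^{-n}[A_{\epsilon}(Z_{\epsilon})] \wedge (F_{\epsilon}^n)^*\omega$, and orbits starting in $V$ never meet $I(f)$. The lemma follows.
\end{proof}

Suppose now that (3) fails for $A$ and $Z$. Let ${\mathcal T}$ be the smallest $k$-subvariety of the Chow variety which contains the point $[Z]$. It is irreducible, projective and of dimension at most $1$. By conjugation, for each rational $\epsilon > 0$ there is an irreducible curve $Z_{\epsilon}$ in ${\mathcal T}$ such that $A_{\epsilon}(Z_{\epsilon})$ is not expanding for $F_{\epsilon}$. Along a subsequence, $Z_{\epsilon}$ converges to a cycle $Z_0$ in ${\mathcal T}$.

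\begin{lemma}\label{line}
The cycle $Z_0$ is a line, it is defined over $k'$, and it meets $\Lambda$ in one point.
\end{lemma}

\begin{proof}
Let $D$ be a component of $Z_0$, and let $t \le 1$ be the transcendence degree over $k$ of its field of definition. The field $k(\Lambda)$ has transcendence degree $4$ over $k$, so $D \not= \Lambda$. By Lemma (\ref{trap}), $D$ lies in a plane containing $\Lambda$.

If $D$ were not a line, it would determine this plane. Lines in a plane depend on two parameters, so we would get $4 \le t + 2$, which is false. Hence $D$ is a line meeting $\Lambda$. Lines meeting $D$ depend on three parameters, so
$$4 \le {\rm trdeg}_k\, k(D, \Lambda) \le t + 3\,\, .$$
It follows that $t = 1$ and that $D$ is algebraic over $k(\Lambda) \subset k'$. In particular $Z_0$ is not a $k$-point of ${\mathcal T}$. So it is generic in ${\mathcal T}$, hence conjugate to $Z$, hence reduced and irreducible. Thus $Z_0 = D$.
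\end{proof}

All $Z_{\epsilon}$ are therefore lines. We may assume that the lines $A_{\epsilon}(Z_{\epsilon})$ converge to a line $D'$. Write $Z_0 \cap \Lambda = \{b\}$ and $B'(b) = [0 : 0 : b_2 : b_3]$. The projection $A_0$ sends $Z_0 \setminus \{b\}$ to one point $c \in \ell$. Put
$$\Pi = B\{b_3x_2 = b_2x_3\}\,\, ,$$
a plane containing $\ell$.

We have $c \in D' \subset \Pi$. Indeed, let points of $Z_{\epsilon}$ converge to a point of $Z_0$. If the limit is not $b$, their images converge to $c$. If the limit is $b$, their images accumulate only on $\Pi$, because ${\rm diag}\,(1, 1, \epsilon, \epsilon)$ preserves the ratio $x_2 : x_3$.

The flag $(c, \Pi)$ is the image under $B$ of a flag defined over $k'$, so it is generic over $k'$. Thus $c \in U(f)$, and $c$ lies on exactly one member $Q = f^*H$ of the pencil. The plane $H$ is spanned by $\Lambda$ and $f(c)$, so it is generic over $k$. Hence $Q$ is irreducible of degree $d \ge 2$, and it is smooth at $c$.

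Only finitely many lines through $c$ lie on $Q$, since otherwise $Q$ would be its own tangent plane at $c$. As $\Pi$ is generic over $k'(c)$ among the planes through $c$, it contains none of these lines. So $D' \not\subset Q$. This means that the curve $f(D')$ lies in no plane containing $\Lambda$.

For small $\epsilon$ the line $A_{\epsilon}(Z_{\epsilon})$ meets $U(f)$. The curves $Z_{\epsilon}' = f(A_{\epsilon}(Z_{\epsilon}))$ have degree at most $d$, and along a subsequence they converge to a cycle containing $f(D')$. By Lemma (\ref{trap}), the curve $A_{\epsilon}(Z_{\epsilon}') = F_{\epsilon}(A_{\epsilon}(Z_{\epsilon}))$ is expanding. Then so is $A_{\epsilon}(Z_{\epsilon})$. This contradiction proves Proposition (\ref{generic}).

\section{Proof of Theorem (\ref{main}) and Corollary (\ref{cor}).}

We may assume that $f$ is not linear. The map $F^{-1}$ is conjugate by $A$ to $A^{-1} \circ f^{-1}$, and $A^{-1}$ is generic over $k$. So Proposition (\ref{generic}) applies in both time directions. Part (2) of it gives the values of $\lambda_1(F)$ and $\lambda_2(F)$. Part (1), applied to $A^{-1} \circ f^{-1}$, gives
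\begin{equation}\label{backward}
F^{-n}(p) \in U(F^{-1}) \quad \text{for all }\, p \in \PP^3(k) \,\text{ and }\, n \ge 0\,\, .
\end{equation}

Since $\htop(F) = \htop(F^{-1})$, we may assume that $d := \deg f \ge \deg f^{-1}$. By \cite{DS05}, we have $h_c(F) \le \htop(F) \le \log d$. So it suffices to prove that $h_c(F) \ge \log d$.

{\it Suppose instead that $h_c(F) < \log \rho < \log d$ for some $\rho$.} Let $S$ and $q$ be given by Theorem (\ref{current}). Below, $n$ denotes a positive multiple of $q$. Let $Y \subset \PP^3$ be an irreducible subvariety of the least dimension on which $S$ has positive mass. We replace $S$ by ${\mathbf 1}_YS$, which still satisfies (1), (2), (3) of Theorem (\ref{current}). Now $S \not= 0$ is carried by $Y$ and has no mass on proper subvarieties of $Y$, and $\dim Y \ge 1$. We shall exclude all possibilities for $Y$.

When $F^i \vert Y$ induces a morphism on a resolution $W$ of $Y$, we denote by $H_i$ the pull-back of ${\mathcal O}(1)$ under it. This is a nef class on $W$. We write $\sigma$ for the linear form of Proposition (\ref{class}), so that $\sigma(H_0) = \Vert S \Vert > 0$.

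\begin{lemma}\label{three}
$Y \not= \PP^3$.
\end{lemma}

\begin{proof}
Suppose that $Y = \PP^3$, and let $W$ resolve both $F^n$ and $F^{-n}$. We have
$$(H_n.H_{-n}^2) = d^{2n}\,\, ,\qquad (H_0.H_{-n}^2) = d^n\,\, ,\qquad (H_0.H_n^2) = \deg F^{-n} \le d^n\,\, .$$
Since $d^nH_0 - H_n$ is effective,
$$(H_n.H_0.H_{-n}) \le d^n(H_0^2.H_{-n}) \le d^{2n}\,\, .$$
Put $\alpha = 2d^{-n}H_n + 5H_{-n}$. Then $(\alpha^3) \ge 150d^n$, whereas
$$3(\alpha^2.H_0) \le 3(4d^{-n} + 20d^n + 25d^n) \le 147d^n\,\, .$$
By Theorem (\ref{siu}), the class $\alpha - H_0$ is big. So Theorem (\ref{current})(1), (2) give
$$\Vert S \Vert \le \sigma(\alpha) \le 2(\rho/d)^n + 5\rho^{-n}\,\, .$$
This is impossible for large $n$, because $1 < \rho < d$.
\end{proof}

Thus $Y$ is a curve or a surface. Put $Y_0 = Y$, and put $Y_{i+1} = F^{-1}(Y_i)$ as long as $Y_i$ meets $U(F^{-1})$.

\begin{lemma}\label{stop}
$Y_a \subset J(F^{-1})$ for some $a \ge 0$.
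\end{lemma}

\begin{proof}
Suppose not. Then $F^{-n}$ is a local isomorphism at a general point of $Y$ and maps $Y$ birationally onto $Y_n$. If $Y$ is a curve, then $S = c[Y]$ with $c > 0$. Theorem (\ref{current})(2) gives $c \deg Y_n \le \rho^{-n}$ for all $n$, which is absurd.

Let $Y$ be a surface. The divisor $F^*Y_i$ has degree $d \deg Y_i$. It is the sum of $Y_{i+1}$ and of multiples of those components $E$ of $J(f)$ for which $F(E) \subset Y_i$. For each component $E$, fix a $k$-point $z_E$ of $f(E)$. If $F(E) \subset Y_i$, then $A(z_E) \in Y_i$, and therefore $F^i(A(z_E)) \in Y$. By Proposition (\ref{generic})(1), this happens for only finitely many $i$. So $\deg Y_{i+1} = d \deg Y_i$ for large $i$, and there is $c > 0$ with $\deg Y_i \ge c\,d^i$ for all $i$.

On a suitable resolution of $Y$ we now have
$$(H_{-n}^2) = \deg Y_n \ge c\,d^n\,\, ,\qquad (H_{-n}.H_0) \le \deg F^{-n} \cdot \deg Y \le d^n \deg Y\,\, .$$
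Fix an integer $t > 2 \deg Y/c$. By Theorem (\ref{siu}), the class $tH_{-n} - H_0$ is big. Hence $\Vert S \Vert \le t\rho^{-n}$ for all $n$, again absurd.
\end{proof}

Put $Z = A^{-1}(Y_a) \subset J(f^{-1})$.

\begin{lemma}\label{small}
$Z$ is not a curve defined over a field of transcendence degree at most $1$ over $k$.
\end{lemma}

\begin{proof}
Otherwise $Y_a$ is expanding by Proposition (\ref{generic})(3), and so is $Y$. As $S$ is a positive multiple of $[Y]$ and $\rho < d$, this contradicts Theorem (\ref{current})(1).
\end{proof}

In particular $Z \not\subset I(f^{-1})$. So $\Gamma := f^{-1}(Z) = F^{-1}(Y_a)$ is defined. It is contained in $I(f)$, hence it is a curve or a point.

\begin{lemma}\label{curve}
$\Gamma$ is not a curve.
\end{lemma}

\begin{proof}
Suppose that it is. Then $\Gamma$ is a component of $I(f)$ and is defined over $k$. By (\ref{backward}), every backward iterate of $F$ is a local isomorphism at a general point of $\Gamma$. So for $n > a$, the map $F^{-n}$ is defined at a general point of $Y$. Its restriction to $Y$ is the dominant map $\pi := F^{-a-1} \vert Y : Y \dashrightarrow \Gamma$ followed by a non-constant map from $\Gamma$.

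If $Y$ is a curve and $S = c[Y]$, then Theorem (\ref{current})(2) gives $c \le \rho^{-n}$ for all large $n$, a contradiction.

Let $Y$ be a surface. Consider resolutions $W$ on which $\pi$ induces a morphism to the normalization of $\Gamma$, and let $\Phi$ be the class of a fiber. The numbers $(H_0.\Phi)$ and $\sigma(\Phi) = \sigma(H_{-a-1})/\deg \Gamma$ are independent of $W$. For $n > a$, the class $H_{-n}$ is numerically a positive integral multiple of $\Phi$. So $0 \le \sigma(\Phi) \le \rho^{-n}$, and hence $\sigma(\Phi) = 0$. On the surface $W$, the form $\sigma$ is intersection with a nef class. By the Hodge index theorem, this class is $c\,\Phi$, where $c = \Vert S \Vert/(H_0.\Phi) > 0$.

Fix an irreducible component $D \subset Y$ of a general fiber of $\pi$. Then $D = F^a(A(Z'))$, where $Z'$ is a component of a fiber of $f^{-1} : Z \dashrightarrow \Gamma$. The surface $Z$ is a component of $J(f^{-1})$, so it is defined over $k$. Hence $Z'$ is defined over a field of transcendence degree at most $1$ over $k$, and $D$ is expanding by Proposition (\ref{generic})(3).

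In particular $Y$ meets $U_n$. Choose $W$ so that $H_n$ is also defined. The strict transform of $D$ is a component of a fiber and $H_n$ is nef. So Theorem (\ref{current})(1) gives
$$\rho^n \ge \sigma(H_n) = c\,(H_n.\Phi) \ge c \int_{D \cap U_n} (F^n)^*\omega\,\, .$$
This is impossible for large $n$, since $D$ is expanding and $\rho < d$.
\end{proof}

\begin{lemma}\label{point}
$\Gamma$ is not a point.
\end{lemma}

\begin{proof}
Suppose that $\Gamma = \{p\}$. Let $E$ be any component of $J(f^{-1})$ containing $Z$. If $f^{-1}(E) \not= \{p\}$, then $Z$ is a curve, and it is a component of the fiber over $p$ of the map $E \dashrightarrow I(f)$. So $Z$ is defined over the algebraic closure of $k(p)$. As $\dim I(f) \le 1$, this contradicts Lemma (\ref{small}). Therefore every such $E$ is contracted to $p$. In particular $p \in \PP^3(k)$.

Let ${\mathcal O}$ be the local ring of $\PP^3$ along $Y_a$. The map $F^{-1}$ induces a local homomorphism $\iota : ({\mathcal O}_p, {\mathfrak m}_p) \to {\mathcal O}$. Let $F_0, \dots, F_3 \in {\mathfrak m}_p$ be the dehomogenized components of $F$. Let $y_0, \dots, y_3 \in {\mathcal O}$ be the homogeneous coordinates divided by one of them which does not vanish on $Y_a$. Since $F \circ F^{-1} = {\rm id}$, we have
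$$\iota(F_i) = s\,y_i \qquad (0 \le i \le 3)\,\, ,$$
where $s \in {\mathcal O}$ has zero set $J(F^{-1})$. By the first paragraph, $\iota({\mathfrak m}_p)$ vanishes on this zero set. So there is an integer $M \ge 1$ with
$$\iota({\mathfrak m}_p^M) \subset s^2{\mathcal O}\,\, .$$

Let $n > a$ and put $x = F^{-(n-a-1)}(p)$. By (\ref{backward}), the map $F^{n-a-1}$ is a local isomorphism at $x$. Moreover $x \notin U_n$, because $p \in I(F)$. Take affine coordinates centered at $x$. Let $P_i$ be the polynomial of degree less than $M$ which is congruent to $F_i \circ F^{n-a-1}$ modulo ${\mathfrak m}_x^M$. Let $G$ be the rational map whose components are $P_0, \dots, P_3$ and all monomials of degree $M$. After homogenizing in degree $M$, it satisfies the assumption of Theorem (\ref{current})(3). Note that $M$ does not depend on $n$.

Pull the components of $G$ back to ${\mathcal O}$ by $F^{-(n-a)}$. Modulo $s^2$, the first four become $sy_0, \dots, sy_3$ and the others become $0$. Dividing by $s$, we see that $G \circ F^{-(n-a)}$ is defined at a general point of $Y_a$, and that its restriction to $Y_a$ is
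$$y \mapsto [y_0 : y_1 : y_2 : y_3 : 0 : \dots : 0]\,\, .$$
Hence $G \circ F^{-n}$ is defined at a general point of $Y$, and on $Y$ it equals $F^{-a}$ followed by a linear embedding.

Let $Y^0$ be a smooth dense Zariski open subset of $Y$ along which $F^{-a}$ is a local isomorphism. As $S$ has no mass on proper subvarieties of $Y$, Theorem (\ref{current})(3) gives
$$0 < \int_{Y^0} S \wedge (F^{-a})^*\omega \le CM\rho^{-n}\,\, .$$
The integral is independent of $n$, so this fails for large $n$.
\end{proof}

Lemmas (\ref{curve}) and (\ref{point}) leave no possibility for $\Gamma$. Hence $h_c(F) = \htop(F) = \log d$, which proves both parts of Theorem (\ref{main}).

Finally we deduce Corollary (\ref{cor}). The birational self maps of a given degree form a quasi-projective variety over $\QQ$ (see \cite{BF13}). So ${\mathcal B}$ is defined over $\overline{\QQ}$, and it is preserved by left composition with the connected group ${\rm PGL}_4$.

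Let $F \in {\mathcal B}$ be generic over $\overline{\QQ}$. Let $k$ be the algebraic closure of its field of definition, and choose $A$ generic over $k$. Then $A \circ F \in {\mathcal B}$ specializes to $F$, so it is also generic over $\overline{\QQ}$. Hence there is $\tau \in {\rm Aut}\,(\CC/\overline{\QQ})$ with
$$F = \tau(A \circ F) = \tau(A) \circ \tau(F)\,\, .$$
Here $\tau(F)$ is defined over $\tau(k)$ and $\tau(A)$ is generic over $\tau(k)$. So Theorem (\ref{main}) applies to $F$, and the corollary follows.

\end{document}
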